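\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}
\numberwithin{equation}{section}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}

\def\C{{\mathbb C}}
\def\G{\Gamma}
\def\g{\gamma}
\def\e{\varepsilon}
\def\om{\omega}
\def\db{\bar\partial}
\def\ddb{i\partial\bar\partial}
\def\W{{\mathcal W}}
\def\H{{\mathcal H}}

\begin{document}

\title[Entropy and integrable sections on coverings]{Entropy and integrable
holomorphic sections on coverings of projective manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
For any K\"ahler metric on a non-uniruled projective $n$-fold, we prove that the
entropy of Brownian motion on a Galois covering is at most $-\frac{n}{n+1}$ times
the mean scalar curvature. We also give numerical criteria for the density of
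$L^p$ holomorphic sections on coverings and for the surjectivity of Poincar\'e
series. Ball quotients show that all three results are sharp.
\end{abstract}

\maketitle

\section{Introduction}

Let $(X,\om)$ be a compact connected K\"ahler manifold of dimension $n\geq1$, and
let $\pi:Y\to X$ be a connected unramified Galois covering with group $\G$. If
$p_t(x,y)$ is the kernel of $e^{t\Delta}$ on $Y$, the {\it entropy} of the
covering, introduced by V.~Kaimanovich~\cite{Ka}, is
$$
\beta(Y)=\lim_{t\to\infty}-\frac1t\int_Y p_t(x,y)\log p_t(x,y)\,dV(y).
$$
The limit exists and does not depend on $x$. It is related to the bottom of the
spectrum $\lambda_0$, the linear drift $\ell$ of Brownian motion and the volume
entropy $h_{\rm vol}$ by the inequalities
\begin{equation}\label{chain}
4\lambda_0\leq\beta,\qquad \ell^2\leq\beta\leq h_{\rm vol}^2
\end{equation}
(see \cite{Ka,Le1,Le2}). The complex ball of holomorphic sectional curvature $-4$
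has Ricci curvature $-2(n+1)$, scalar curvature $-4n(n+1)$ and entropy $4n^2$.
We are interested in the following

\medskip

\noindent{\bf Problem.} {\it Does the comparison $\beta(Y)\leq4n^2$ hold when
only the scalar curvature of $\om$ is assumed to be at least $-4n(n+1)$?}

\medskip

O.~Munteanu~\cite{Mu} proved this comparison for the universal covering under the
stronger assumption ${\rm Ric}\geq-2(n+1)$, after X.~Wang~\cite{Wa} had treated
the Riemannian analogue. Under a scalar curvature bound, the two ends of
(\ref{chain}) behave differently in Riemannian geometry. With suitable
topological hypotheses, the sharp bound for $\lambda_0$ survives, by work of
O.~Munteanu and Jiaping Wang~\cite{MW} and of Jinmin Wang and B.~Zhu (see
\cite{WZ}). The sharp bound for $h_{\rm vol}$, conjectured in dimension three by
Agol, Storm and Thurston, was disproved by D.~Kazaras, A.~Song and
K.~Xu~\cite{KSX}. The entropy $\beta$ lies between these two invariants.

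Some restriction on $X$ is necessary: the product of a curve of genus two with a
small round ${\mathbb P}^1$ has positive scalar curvature, and its universal
covering has positive entropy. We show that, for projective manifolds, it is
enough to exclude the uniruled ones. Moreover, only the mean value of the scalar
curvature $S$ matters, namely the cohomological quantity
$$
\overline S=\frac{1}{{\rm Vol}(X)}\int_X S\,dV
=-4\pi n\,\frac{c_1(K_X)\cdot[\om]^{n-1}}{[\om]^n}.
$$

\begin{theo}\label{entropy}
Let $X$ be a non-uniruled projective manifold of dimension $n$, let $\om$ be any
K\"ahler form on $X$, and let $Y\to X$ be any connected Galois covering. Then
$$
\beta(Y)\leq-\frac{n}{n+1}\,\overline S.
$$
Equality holds for the universal covering of a compact ball quotient with its
complex hyperbolic metric.
\end{theo}

The constant $n/(n+1)$ comes from an integrability property of holomorphic
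sections. For a line bundle $L$ on $X$ and $p>0$, let $H^0_{(p)}(Y,L)$ be the
space of holomorphic sections $s$ of $\pi^*L$ with $\int_Y|s|^p\,dV<\infty$. The
metrics are pulled back from $X$, so this space does not depend on them. We use
additive notation for line bundles.

\begin{theo}\label{density}
Let $X$ be a projective manifold of dimension $n$, let $L$ be a line bundle on
$X$ and let $0<p\leq2$. Assume that
\begin{equation}\label{hypp}
L-K_X\quad\hbox{and}\quad L-\frac{2n}{(n+1)p}\,K_X\quad\hbox{are ample.}
\end{equation}
Then, for every connected Galois covering $Y\to X$, each element of
$H^0_{(2)}(Y,L)$ is a locally uniform limit of elements of $H^0_{(p)}(Y,L)$.
\end{theo}

The case $p=1$ is related to a classical question on the Poincar\'e series map
$$
P:H^0_{(1)}(Y,L)\longrightarrow H^0(X,L),\qquad Ps=\sum_{\g\in\G}\g^*s.
$$

\noindent{\bf Second problem.} {\it How positive must $L$ be for $P$ to be
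surjective?}

\medskip

C.~Earle~\cite{Ea} treated certain homogeneous domains, and
J.~Koll\'ar~\cite[Chapter 7]{Kol} gave a general criterion in terms of conditions
on the Bergman kernel of $Y$. Z.~Lu and S.~Zelditch~\cite{LZ} proved surjectivity
for all large powers of a positive bundle, and left open the determination of the
least admissible power. Their method compares the decay of the Bergman kernel
with the growth of $\G$; see \cite{MM,ILMM} for further results on large powers.
The following criterion involves neither the group nor a metric.

\begin{theo}\label{poincare}
Let $X$ be a projective manifold of dimension $n$ and let $L$ be a line bundle
such that
\begin{equation}\label{hypone}
L-K_X\quad\hbox{and}\quad L-\frac{2n}{n+1}\,K_X\quad\hbox{are ample.}
\end{equation}
Then $P$ is surjective for every connected Galois covering of $X$.
\end{theo}

In every dimension, Theorems~\ref{density} and~\ref{poincare} become false if the
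second class in (\ref{hypp}) or (\ref{hypone}) is only assumed to be nef
(Section~\ref{ball}).

\bigskip

The proofs play two estimates against each other. First, using the
Monge--Amp\`ere theory of Bedford and Taylor, we construct on every covering a
positive function $w$ such that $-w$ is almost plurisubharmonic and $w\in L^k$
for all $k>n$. This is a counterpart of B\l ocki's inequality~\cite{Bl} for
negative plurisubharmonic functions. Second, the twisted $L^2$ estimate of
Donnelly--Fefferman and Ohsawa--Takegoshi~\cite{DF,OT} allows us to insert the
weight $w^{-a}$, for any $a<1$, at almost no cost in curvature. This form of the
estimate goes back to Berndtsson and Charpentier~\cite{BC}, and
B.-Y.~Chen~\cite{Ch} used it to study the integrability of Bergman kernels of
domains. We apply it with the metric $|s|^{p-2}$, as in the $L^{2/m}$ extension
theorem of Berndtsson and P\u aun~\cite{BP}. H\"older's inequality then lowers
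the exponent $p$ to any number larger than $\frac{n}{n+1}p$. An integrable
section bounds the entropy by Jensen's inequality. For Theorem~\ref{poincare}, we
carry weighted $L^2$ solutions of $\db$ through a double complex. This technique
appears for \v Cech cochains in V.~Koziarz's paper~\cite{Koz}; here it is applied
to the chains of the group $\G$.

Projectivity is used to produce holomorphic sections, and we do not treat
non-projective K\"ahler manifolds. We also do not classify the cases of equality
in Theorem~\ref{entropy}.

\bigskip

Together with (\ref{chain}), Theorem~\ref{entropy} gives the following answer to
the first problem.

\begin{coro}
Let $(X,\om)$ be a non-uniruled projective manifold with a K\"ahler metric such
that $\overline S\geq-4n(n+1)$. Then every connected Galois covering satisfies
$\beta\leq4n^2$, and consequently $\ell\leq2n$ and $\lambda_0\leq n^2$.
\end{coro}

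\section{Preliminary material}

In the rest of the paper, $X$ is projective. Functions, forms and bundles on $X$
are pulled back to $Y$ without change of notation. Each line bundle $M$ on $X$
carries a smooth Hermitian metric $h_M$ with curvature form
$\theta_M\in2\pi c_1(M)$. The metric on $K=K_X$ is the one induced by $\om$, so
that $\theta_K=-{\rm Ric}(\om)$. We have
\begin{equation}\label{trace}
\Delta f=2\,{\rm tr}_\om(\ddb f),\qquad S=-2\,{\rm tr}_\om\theta_K.
\end{equation}
Sections of $K+F$ are identified with $F$-valued $(n,0)$-forms. By the mean value
inequality on balls of a fixed radius, the elements of $H^0_{(p)}(Y,M)$ are
bounded. Hence $H^0_{(p)}(Y,M)\subset H^0_{(p')}(Y,M)$ for $p\leq p'$.

Fix a word length $|\g|$ on $\G$ and a function $\chi\in C^\infty_c(Y)$ with
$\chi\geq0$ and $\sum_\g\chi\circ\g=1$. The function
$\varrho=\sum_\g|\g|\,\chi\circ\g$ is proper, and its first and second
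derivatives are bounded. Composing $\varrho/R$ with a cut-off function, we obtain
for $R\geq1$ functions $\chi_R\in C^\infty_c(Y,[0,1])$ such that
\begin{equation}\label{cutoff}
\chi_R=1\ \hbox{ on }\{\varrho\leq R\},\qquad
|d\chi_R|+|\ddb\chi_R|\leq C/R.
\end{equation}

We need the following known results. Part (a) is a special case of
\cite[Proposition 3.1]{De2}, part (b) is \cite[Lemme 6.9]{De1}, and part (c) is
in \cite{BT1,BT2}.

\begin{prop}\label{known}
{\rm (a)} Let $\Omega$ be a Stein $n$-fold with a K\"ahler form $\om$, and let
$F$ be a line bundle with a smooth metric of curvature $\theta$. Let
$\eta,\lambda$ be smooth bounded positive functions such that
$$
\eta\,\theta-\ddb\eta-\lambda^{-1}i\partial\eta\wedge\db\eta\geq g\,\om
$$
for a continuous function $g>0$. If $q\geq1$ and $f$ is a $\db$-closed $L^2$
$(n,q)$-form with values in $F$ such that $\int g^{-1}|f|^2<\infty$, then
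$f=\db u$ with $\int(\eta+\lambda)^{-1}|u|^2\leq2\int g^{-1}|f|^2$.

{\rm (b)} If $u$ and $f$ are $L^2_{\rm loc}$ forms and $\db u=f$ outside a
hypersurface, then $\db u=f$ everywhere.

{\rm (c)} The measure $(\ddb u)^n$ is defined for bounded plurisubharmonic $u$,
and its mass on a compact set is bounded in terms of $\sup|u|$. For such
functions $u,u'$, we have $(\ddb\max(u,u'))^n=(\ddb u)^n$ on $\{u>u'\}$. Given a
relatively compact coordinate ball $U$, there is a plurisubharmonic function
$\widehat u\geq u$ which equals $u$ outside $U$ and satisfies
$(\ddb\widehat u)^n=0$ on $U$.
\end{prop}

For $\e>0$, let $\W_\e$ be the set of bounded functions $w\geq0$ on $Y$, not
identically zero, such that $-w$ is quasi-plurisubharmonic and
\begin{equation}\label{super}
\ddb w\leq\e\,w\,\om
\end{equation}
in the sense of currents. In a coordinate chart, (\ref{super}) says that
$\Delta_Hw\leq\e({\rm tr}_H\om)\,w$ for every constant positive definite
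Hermitian matrix $H$, where $\Delta_H$ is the associated Laplacian. The standard
properties of supersolutions of linear elliptic equations therefore apply. By the
strong minimum principle, every $w\in\W_\e$ is positive. Being lower
semicontinuous, it is bounded away from zero on compact sets. The set $\W_\e$
contains the positive constants, and it is stable under $\G$, positive multiples,
finite minima and uniformly convergent sums.

\begin{lemma}\label{twisted}
Let $F$ be a line bundle on $X$, and let $h$ be a singular Hermitian metric on
$\pi^*F$ with curvature at least $c\,\om$, where $c>0$. Let $w\in\W_{c/2}$,
$0<a<1$ and $q\geq1$. For every $\db$-closed $F$-valued $(n,q)$-form $f$ on $Y$
with $\int_Y|f|_h^2w^{-a}<\infty$, there is $u$ such that $\db u=f$ and
$$
\int_Y|u|_h^2\,w^{-a}\,dV\leq\frac{8}{c(1-a)}\int_Y|f|_h^2\,w^{-a}\,dV.
$$
\end{lemma}

\begin{proof}
Choose a hypersurface $Z\subset X$ such that $X\setminus Z$ is affine and $F$ is
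trivial on it. The manifold $\Omega=Y\setminus\pi^{-1}(Z)$ covers a Stein
manifold, so it is Stein. On $\Omega$ we write $h=e^{-\phi}$ with
$\ddb\phi\geq c\,\om$.

Embed $\Omega$ in some $\C^m$ and choose a holomorphic submersive retraction $r$
of a neighbourhood onto $\Omega$. Let $\Omega'\Subset\Omega$ be a Stein open set.
Convolve $\phi\circ r$ and $w\circ r$ with radial kernels of shrinking support,
and restrict the results to $\Omega'$. We get smooth functions $\phi_j$
decreasing to $\phi$, and smooth functions $w_j$ which converge pointwise to $w$
and stay between two positive constants. The inequalities satisfied by
$\phi\circ r$ and $w\circ r$ are linear, and $r^*\om$ is continuous. Thus, for
large $j$,
$$
\ddb\phi_j\geq\tfrac78c\,\om,\qquad\ddb w_j\leq\tfrac58c\,w_j\,\om
\qquad\hbox{on }\Omega'.
$$
Take $\eta=w_j^a$ and $\lambda=\frac{a}{1-a}w_j^a$. The gradient terms cancel,
and
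$$
\eta\,\ddb\phi_j-\ddb\eta-\lambda^{-1}i\partial\eta\wedge\db\eta
=w_j^a\Bigl(\ddb\phi_j-a\,\frac{\ddb w_j}{w_j}\Bigr)\geq\frac c4\,w_j^a\,\om.
$$
Since $\eta+\lambda=w_j^a/(1-a)$, Proposition~\ref{known}(a) gives a solution on
$\Omega'$ which satisfies the required estimate with the weight
$e^{-\phi_j}w_j^{-a}$. The right-hand side converges as $j\to\infty$, by
dominated convergence. We take a weak limit of the solutions, and then another
one as $\Omega'$ exhausts $\Omega$. This gives a solution on $\Omega$ with the
stated estimate. The metric $h\,w^{-a}$ is locally bounded below on $Y$, so
Proposition~\ref{known}(b) extends the equation to $Y$.
\end{proof}

For $w=1$ this is H\"ormander's estimate, and it has the following familiar
consequence.

\begin{lemma}\label{peak}
There is a constant $C_0=C_0(X,\om)$ with the following property. Let $F$ be a
line bundle and $v$ a quasi-plurisubharmonic function on $X$ such that
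$\theta_F+\ddb v\geq C_0\,\om$. If $e^{-v}$ is integrable near $y\in Y$, there is
a holomorphic section $s$ of $K+F$ on $Y$ with $s(y)\neq0$ and
$\int_Y|s|^2e^{-v}\,dV<\infty$.
\end{lemma}

\begin{proof}
As $X$ is compact, we can choose $C_0$ so that, for each $y$, there is a
compactly supported function $\varphi\leq0$, smooth away from $y$, equal to
$n\log|z|^2$ in coordinates near $y$, with $\ddb\varphi\geq-(C_0-1)\om$. Let
$s_0$ be a smooth section supported in a neighbourhood of $y$ where $e^{-v}$ is
integrable, holomorphic near $y$ and non-zero at $y$. Solve $\db u=\db s_0$ with
the metric $h_Fe^{-v-\varphi}$. Then $u(y)=0$, and we take $s=s_0-u$.
\end{proof}

\section{Proof of the theorems}

\subsection{Construction of an integrable weight}

The dimension enters the constants through the following statement.

\begin{prop}\label{weight}
For every $\e>0$, there is $w\in\W_\e$ which belongs to $L^k(Y)$ for all $k>n$.
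\end{prop}

\begin{proof}
We may assume that $\e\leq1$. Fix a small open ball $B\Subset Y$. For
$0<\nu\leq1$, let $V_\nu$ be the upper semicontinuous regularization of
$$
\sup\{u:\ u\hbox{ is $\nu\om$-plurisubharmonic on }Y,\ u\leq0,\
u\leq-1\hbox{ on }B\}.
$$
The constant $-1$ belongs to this family, and so does $-\chi_R$ for large $R$, by
(\ref{cutoff}). Hence $V_\nu$ is $\nu\om$-plurisubharmonic, has compact support,
takes its values in $[-1,0]$, and equals $-1$ on $B$. We claim that
\begin{equation}\label{volume}
{\rm Vol}\,\{V_\nu<0\}\leq C\nu^{-n},
\end{equation}
where $C$ does not depend on $\nu$.

Put $m=(\nu\om+\ddb V_\nu)^n$. Every point of the open set
$\{V_\nu<0\}\setminus\overline B$ has a neighbourhood disjoint from $\overline B$
on which $\nu\om=\ddb g$ and $\sup(V_\nu+g)<\inf g$. Apply the last assertion of
Proposition~\ref{known}(c) to $V_\nu+g$ on a smaller ball. By the maximum
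principle, the resulting modification of $V_\nu$ is still negative there, so it
belongs to the defining family and equals $V_\nu$. Thus $m$ vanishes on
$\{V_\nu<0\}\setminus\overline B$. The first assertion of
Proposition~\ref{known}(c) now gives
$$
m(\{V_\nu<0\})=m(\{V_\nu<0\}\cap\overline B)\leq C',
$$
uniformly in $\nu$.

For $\delta>0$, put $m_\delta=(\nu\om+\ddb\max(V_\nu,-\delta))^n$. Both potentials
have compact support, so $m_\delta-m$ has total mass zero by Stokes' theorem. The
two measures agree on $\{V_\nu>-\delta\}$. They therefore give the same mass to
$\{V_\nu\leq-\delta\}$. On the open set $\{V_\nu<-\delta\}$ we have
$m_\delta=\nu^n\om^n$. It follows that
$$
\nu^n\int_{\{V_\nu<-\delta\}}\om^n\leq m(\{V_\nu\leq-\delta\})\leq C',
$$
and (\ref{volume}) follows when $\delta\to0$.

Now set $u_j=2^{-j}-V_{\e2^{-j}}$ for $j\geq0$. Since $u_j\geq2^{-j}$,
$$
\ddb u_j\leq\e2^{-j}\om\leq\e\,u_j\,\om.
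$$
So $u_j\in\W_\e$, and the functions $\min(u_0,\dots,u_j)$ form a decreasing
sequence in $\W_\e$, bounded by $2$. Let $w$ be the lower semicontinuous
regularization of the limit. It agrees with the limit almost everywhere, $-w$ is
quasi-plurisubharmonic, and (\ref{super}) passes to the limit. Also $w\geq1$ on
$B$. Hence $w\in\W_\e$.

Finally, $w\leq2^{-j}$ wherever $V_{\e2^{-j}}=0$. By (\ref{volume}),
$$
{\rm Vol}\,\{w>2^{-j}\}\leq C\e^{-n}2^{jn}.
$$
As $w$ is bounded, this shows that $w\in L^k$ for $k>n$.
\end{proof}

\subsection{Approximation by sections with faster decay}\label{decay}

In this section and in the next one, we prove the following

\begin{prop}\label{key}
Let $M$ be a line bundle on $X$ and let $0<p_0<2$. Assume that
\begin{itemize}
\item[(i)] the real class $\frac{p_0}{2}M-K$ is ample;
\item[(ii)] $v\leq0$ is a quasi-plurisubharmonic function on $X$ such that
$\theta_M-\theta_K+\ddb v\geq c\,\om$ for some $c>0$.
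\end{itemize}
Let $r>\frac{n}{n+1}p_0$. Then every holomorphic section $s$ of $M$ on $Y$ with
$\int_Y|s|^2e^{-v}\,dV<\infty$ is a locally uniform limit of elements of
$H^0_{(r)}(Y,M)$.
\end{prop}

By (i), after decreasing $c$, there is a smooth function $v'$ on $X$ with
$\frac{p_0}2\theta_M-\theta_K+\ddb v'\geq c\,\om$. For $0<p\leq2$, set
$$
\tau(p)=\frac{\max(p-p_0,0)}{2-p_0},\qquad
v_p=\tau(p)\,v+(1-\tau(p))\,v'.
$$
Taking convex combinations of the two curvature inequalities, we obtain
\begin{equation}\label{curv}
\frac p2\,\theta_M-\theta_K+\ddb v_p\geq c\,\om\qquad(p_0\leq p\leq2).
\end{equation}
Fix $w\in\W_{c/2}$ as in Proposition~\ref{weight}. For $0\leq b<1$, let $\H(p,b)$
be the space of holomorphic sections $s$ of $M$ on $Y$ such that
$$
\int_Y|s|^p\,e^{-\tau(p)v}\,w^{-b}\,dV<\infty.
$$
Replacing $\tau(p)v$ by $v_p$ does not change this space. Since $w$ is bounded,
$\H(p,b)$ decreases as $b$ increases. Closures are taken for the topology of
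locally uniform convergence.

\begin{lemma}\label{gain}
If $p_0\leq p\leq2$ and $0\leq b<1$, then $\H(p,0)$ is contained in the closure
of $\H(p,b)$.
\end{lemma}

\begin{proof}
We first show that, for $0\leq b<a<1$,
\begin{equation}\label{step}
\H(p,b)\subset\overline{\H(p,b')},\qquad
b'=\frac p2\,a+\Bigl(1-\frac p2\Bigr)b.
\end{equation}
Let $s\in\H(p,b)$ be non-zero. On $F=M-K$, consider the singular metric
$$
h=h_Mh_K^{-1}\,|s|^{p-2}\,e^{-v_p}.
$$
Since $\ddb\log|s|^2\geq-\theta_M$, its curvature is at least $c\,\om$ by
(\ref{curv}). Moreover $|s|_h^2=|s|^pe^{-v_p}$ is integrable.

Let $m_R>0$ be the infimum of $w$ on the support of $\chi_R$, and put
$$
w_R=\min(1,w/m_R)\in\W_{c/2}.
$$
This function equals $1$ on the support of $\chi_R$. Lemma~\ref{twisted} and
(\ref{cutoff}) give a solution of $\db u_R=\db(\chi_Rs)$ with
$$
\int_Y|u_R|_h^2\,w_R^{-a}\,dV\leq\frac{C}{R^2}\int_Y|s|^pe^{-v_p}\,dV,
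$$
where $C$ is independent of $R$. The section $s_R=\chi_Rs-u_R$ is holomorphic.
As $w_R\leq1$ and $h$ is locally bounded below, $s_R$ tends to $s$ in
$L^2_{\rm loc}$, hence locally uniformly.

For each fixed $R$, we have $w^{-a}\leq m_R^{-a}w_R^{-a}$. Consequently
$$
\int_Y|s_R|^2\,|s|^{p-2}\,e^{-v_p}\,w^{-a}\,dV<\infty.
$$
Almost everywhere,
$$
|s_R|^pe^{-v_p}w^{-b'}
=\bigl(|s_R|^2|s|^{p-2}e^{-v_p}w^{-a}\bigr)^{p/2}
\bigl(|s|^pe^{-v_p}w^{-b}\bigr)^{1-p/2}.
$$
By H\"older's inequality, $s_R\in\H(p,b')$. This proves (\ref{step}).

Starting from $0$, the iterates of the map $b\mapsto b'$ increase to $a$. As $a$
can be chosen arbitrarily close to $1$, finitely many applications of
(\ref{step}) prove the lemma.
\end{proof}

\subsection{Lowering the exponent}

Let $p_0\leq p\leq2$ and $\frac{n}{n+1}p<r<p$. Then $r/(p-r)>n$, so we can choose
$b<1$ with $br/(p-r)>n$. We also have $\tau(r)\leq\frac rp\tau(p)$ and $v\leq0$.
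H\"older's inequality gives
$$
\int_Y|s|^re^{-\tau(r)v}\,dV\leq
\Bigl(\int_Y|s|^pe^{-\tau(p)v}w^{-b}\,dV\Bigr)^{r/p}
\Bigl(\int_Yw^{br/(p-r)}\,dV\Bigr)^{1-r/p}.
$$
The last integral is finite by Proposition~\ref{weight}. Thus
$\H(p,b)\subset\H(r,0)$, and Lemma~\ref{gain} yields
\begin{equation}\label{lower}
\H(p,0)\subset\overline{\H(r,0)}\qquad
\Bigl(p_0\leq p\leq2,\quad\frac{n}{n+1}\,p<r<p\Bigr).
\end{equation}

\begin{proof}[Proof of Proposition~\ref{key}]
The spaces $H^0_{(r)}(Y,M)$ increase with $r$, so we may assume that $r<p_0$.
Applying (\ref{lower}) finitely many times, we pass from the exponent $2$ to the
exponent $p_0$. One more application gives $\H(2,0)\subset\overline{\H(r,0)}$.
Since $\tau(2)=1$ and $\tau(r)=0$, this is the assertion.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{density}]
Choose $p_0$ such that $2/p_0$ is slightly larger than
$\max\bigl(1,\frac{2n}{(n+1)p}\bigr)$. Then $p_0<2$ and $p>\frac{n}{n+1}p_0$.
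By (\ref{hypp}) and the openness of ampleness, $\frac{p_0}{2}L-K$ is ample. As
$L-K$ is ample, condition (ii) of Proposition~\ref{key} holds for $M=L$ with a
smooth function $v$. The proposition, with $r=p$, gives the result.
\end{proof}

\subsection{The entropy estimate}

\begin{lemma}\label{jensen}
Let $\kappa\geq0$ and let $f:Y\to[-\infty,\infty)$ be locally integrable. Assume
that $e^f$ is continuous, bounded and integrable, and that $\Delta f\geq-\kappa$
in the sense of distributions. Then $\beta(Y)\leq\kappa$.
\end{lemma}

\begin{proof}
Choose $x$ with $f(x)>-\infty$. The function $f_j=\max(f,-j)$ is bounded and
continuous, and $\Delta f_j\geq-\kappa$. So $f_j-\kappa t$ is a subsolution of the
heat equation, bounded on bounded time intervals. Since $Y$ is complete with
bounded curvature, the parabolic maximum principle gives
$e^{t\Delta}f_j\geq f_j-\kappa t$. Letting $j\to\infty$, we obtain
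$$
\int_Yp_t(x,y)f(y)\,dV(y)\geq f(x)-\kappa t.
$$
Jensen's inequality for the probability measure $p_t(x,\cdot)\,dV$ reads
$$
\int_Yp_t(x,y)\log\frac{e^{f(y)}}{p_t(x,y)}\,dV(y)\leq\log\int_Ye^f\,dV.
$$
Therefore
$$
-\int_Yp_t\log p_t\,dV\leq\kappa t-f(x)+\log\int_Ye^f\,dV.
$$
Divide by $t$ and let $t\to\infty$.
\end{proof}

\begin{proof}[Proof of the inequality in Theorem~\ref{entropy}]
Since $X$ is not uniruled, $K$ is pseudo-effective \cite{BDPP}. Thus there is a
quasi-plurisubharmonic function $\psi\leq0$ on $X$ with $\theta_K+\ddb\psi\geq0$.
In particular $\overline S\leq0$. Fix an ample line bundle $A$ with
$\theta_A\geq C_0\,\om$. For an integer $N\geq2$, set
$$
M=NK+A,\qquad p_0=\frac2N,\qquad v=(N-1)\psi.
$$
Then $\frac{p_0}{2}M-K=\frac1NA$ is ample, and
$\theta_M-\theta_K+\ddb v\geq\theta_A$. So the hypotheses of
Proposition~\ref{key} hold.

At a point where $\psi$ is finite, its Lelong number vanishes, and $e^{-v}$ is
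integrable nearby by Skoda's theorem. Lemma~\ref{peak} then gives a non-zero
holomorphic section of $M$ on $Y$ which is square integrable against $e^{-v}$.
Let $\alpha>\frac{n}{n+1}$ and $r=2\alpha/N$. By Proposition~\ref{key}, there is
a non-zero section $s\in H^0_{(r)}(Y,M)$.

We have $\ddb\log|s|^r\geq-\alpha(\theta_K+\theta_A/N)$. By (\ref{trace}),
$$
\Delta\log|s|^r\geq-g,\qquad
g=\alpha\Bigl(-S+\frac2N\,{\rm tr}_\om\theta_A\Bigr).
$$
The function $g$ is defined on $X$, and its mean value is
$\kappa=\alpha(-\overline S+C_A/N)$, where $C_A>0$ is independent of $N$. Solve
$\Delta u=g-\kappa$ on $X$. The function $f=\log|s|^r+u$ satisfies the hypotheses
of Lemma~\ref{jensen}. Hence
$$
\beta(Y)\leq\alpha\Bigl(-\overline S+\frac{C_A}{N}\Bigr).
$$
Let $N\to\infty$ and $\alpha\to\frac{n}{n+1}$.
\end{proof}

\subsection{Construction of Poincar\'e series via group homology}

We now prove Theorem~\ref{poincare}. Put $F=L-K$ and choose its metric so that
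$\theta_F>0$. The first step is to find a weight which is compatible with the
action of $\G$.

\begin{lemma}\label{tempered}
There is a locally bounded positive function $W$ on $Y$, bounded away from zero,
such that
\begin{itemize}
\item[(a)] $1/W$ is integrable;
\item[(b)] for each $\g\in\G$, the ratio $(W\circ\g)/W$ is bounded;
\item[(c)] for $q\geq1$, every $\db$-closed $F$-valued $(n,q)$-form in
$L^2(W\,dV)$ has a $\db$-primitive in $L^2(W\,dV)$.
\end{itemize}
\end{lemma}

\begin{proof}
By (\ref{hypone}), there is $\mu>\frac{n-1}{n+1}$ such that $F-\mu K$ is ample.
For a large integer $N$, put
$$
p=\frac{2n}{(n+1)\mu N}.
$$
Then $p\leq2$, and $NF$ satisfies (\ref{hypp}) for this exponent. By
Lemma~\ref{peak}, the sections in $H^0_{(2)}(Y,NF)$ have no common zero.
Theorem~\ref{density} therefore provides $s_1,\dots,s_m\in H^0_{(p)}(Y,NF)$
without common zero on a compact set whose translates cover $Y$.

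Choose $0<\rho<1$ with $\sum_\g\rho^{|\g|}<\infty$, and set
$$
E=\sum_{\g\in\G}\rho^{|\g|}\sum_{j=1}^m|s_j|^p\circ\g.
$$
This function is continuous, positive, bounded and integrable. It satisfies
$\rho^{|\g|}E\leq E\circ\g\leq\rho^{-|\g|}E$ and
$$
\ddb\log E\geq-\frac{Np}{2}\,\theta_F=-\frac{n}{(n+1)\mu}\,\theta_F.
$$
By the choice of $\mu$, there are numbers $\alpha$ and $a$ such that
$$
\frac{n-1}{n}<\alpha<\min\Bigl(1,\frac{(n+1)\mu}{n}\Bigr),
\qquad n(1-\alpha)<a<1.
$$
The metric $h_FE^{-\alpha}$ has curvature at least $c\,\om$ for some $c>0$.

Take $w\in\W_{c/2}$ as in Proposition~\ref{weight}, and replace it by
$\sum_\g\rho^{|\g|}w\circ\g$. The new function still belongs to $\W_{c/2}$ and to
$L^k$ for all $k>n$, and now $\rho^{|\g|}w\leq w\circ\g\leq\rho^{-|\g|}w$.
Define $W=E^{-\alpha}w^{-a}$. Property (b) is clear, and (c) is
Lemma~\ref{twisted}. Finally,
$$
\int_YE^\alpha w^a\,dV\leq\Bigl(\int_YE\,dV\Bigr)^\alpha
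\Bigl(\int_Yw^{a/(1-\alpha)}\,dV\Bigr)^{1-\alpha}<\infty,
$$
because $a/(1-\alpha)>n$.
\end{proof}

Let ${\mathcal A}^q$ be the space of $F$-valued $(n,q)$-forms $u$ on $Y$ such that
$u$ and $\db u$ belong to $L^2(W\,dV)$. Let ${\mathcal C}^q\subset{\mathcal A}^q$
be the subspace of smooth forms with compact support. By Lemma~\ref{tempered},
$({\mathcal A}^\bullet,\db)$ is a complex of $\C\G$-modules for the action
$\g u=(\g^{-1})^*u$, and it is exact in positive degrees. By the Cauchy--Schwarz
inequality, its elements are integrable. Hence $Pu=\sum_\g\g u$ is defined on
${\mathcal A}^q$.

Each ${\mathcal C}^q$ is a projective $\C\G$-module. Indeed, put
$u_\g=\chi\cdot\g^{-1}u$, which vanishes for all but finitely many $\g$. The map
$u\mapsto\sum_\g\g\otimes u_\g$ is an equivariant section of the natural
surjection from the free module $\C\G\otimes_\C{\mathcal C}^q$ onto
${\mathcal C}^q$. Moreover,
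\begin{equation}\label{kernel}
u-\chi\,Pu=\sum_\g(\g u_\g-u_\g).
\end{equation}

Let $(R_\bullet,\delta)$ be a resolution of $\C$ by free right $\C\G$-modules,
with $R_0=\C\G$. On $R_j\otimes_\G{\mathcal A}^q$, the operators $\delta$ and
$\db$ commute. The image of $\delta$ in
$R_0\otimes_\G{\mathcal A}^q={\mathcal A}^q$ is spanned by the elements
$\g u-u$, so it is annihilated by $P$. By projectivity, the complex
$R_\bullet\otimes_\G{\mathcal C}^q$ is exact in positive degrees. By
(\ref{kernel}), the image of its last differential is the kernel of $P$ on
${\mathcal C}^q$.

Let $\sigma\in H^0(X,L)$ and put $c_0=\chi\sigma$. Then $Pc_0=\sigma$ and
$P\db c_0=0$. We construct successively $c_q\in R_q\otimes_\G{\mathcal C}^q$ such
that
$$
\delta c_{q+1}=\db c_q\qquad(0\leq q\leq n),
$$
with $c_{n+1}=0$ for degree reasons. This is possible for $q=0$ because
$P\db c_0=0$, and for $q\geq1$ because $\delta\db c_q=\db\db c_{q-1}=0$.

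We then go back down. Starting from $b_{n+1}=0$, we construct
$b_q\in R_q\otimes_\G{\mathcal A}^{q-1}$ such that
$$
\db b_q=c_q-\delta b_{q+1}\qquad(q=n,\dots,1).
$$
The right-hand side is $\db$-closed. This is clear for $q=n$, and for $q<n$ we
have
\begin{equation}\label{closed}
\db(c_q-\delta b_{q+1})=\delta c_{q+1}-\delta(c_{q+1}-\delta b_{q+2})=0.
\end{equation}
Since $R_q\otimes_\G{\mathcal A}^\bullet$ is a direct sum of copies of
${\mathcal A}^\bullet$, the equation for $b_q$ can be solved.

Finally, set $s=c_0-\delta b_1\in{\mathcal A}^0$. The computation (\ref{closed})
with $q=0$ shows that $s$ is holomorphic. It is integrable, and
$Ps=Pc_0=\sigma$. This proves Theorem~\ref{poincare}. \qed

\subsection{The case of ball quotients}\label{ball}

Let $Y$ be the unit ball of $\C^n$ with holomorphic sectional curvature $-4$. Let
$X=\G\backslash Y$, where $\G\subset SU(n,1)$ is a torsion-free cocompact
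lattice. Here $\lambda_0=n^2$ and $h_{\rm vol}=2n$, so (\ref{chain}) gives
$\beta=4n^2$. As $S=-4n(n+1)$, equality holds in Theorem~\ref{entropy}.

The tautological bundle descends to an ample line bundle $H$ on $X$ with
$K=(n+1)H$. Sections of $mH$ on $Y$ are represented by holomorphic functions $f$,
and the $L^p$ condition is
$$
\int_{|z|<1}|f(z)|^p\,(1-|z|^2)^{mp/2-n-1}\,d\lambda(z)<\infty,
$$
where $d\lambda$ is the Lebesgue measure. The spherical means of $|f|^p$ increase
with the radius. Hence $H^0_{(p)}(Y,mH)\neq0$ if and only if $mp>2n$.

Take $L=mH$ with $m>n+1$, and $p=2n/m$. Then $L-K$ is ample and
$L-\frac{2n}{(n+1)p}K$ is numerically trivial. However, $H^0_{(p)}(Y,L)=0$ while
$H^0_{(2)}(Y,L)\neq0$. So Theorem~\ref{density} is sharp.

Now take $L=2nH$. Then $L-\frac{2n}{n+1}K$ is numerically trivial and
$H^0_{(1)}(Y,L)=0$. If $n\geq2$, the bundle $L-K$ is ample. Kodaira's vanishing
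theorem and Hirzebruch's proportionality principle give
$h^0(X,L)=\binom{2n-1}{n}H^n>0$. If $n=1$, the two conditions in (\ref{hypone})
coincide, and $L=K$ has non-zero sections. In both cases $P$ is not surjective,
so Theorem~\ref{poincare} is sharp.

\end{document}
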